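\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{parskip,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\local}{\textsf{LOCAL}}
\newcommand{\slocal}{\textsf{SLOCAL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}

\title{Superlogarithmic Lower Bounds for Low-Diameter Orderings\\ and Distributed Greedy Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Network decompositions let a network of $n$ nodes run any greedy algorithm in $O(\log^2 n)$ rounds. This paper shows that no method, whether based on clustering or not, can bring this cost down to nearly logarithmic. We give a locally checkable problem that has a greedy algorithm of radius one and needs
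\[
\Omega\big((\log n/\log\log n)^{3/2}\big)
\]
rounds in the \local{} model. The bound holds for randomized and quantum algorithms, even if the network is known in advance. To our knowledge, it is the first superlogarithmic separation between the sequential and the distributed model of locality. Further results include:

-- There are graphs in which every ordering of the nodes has an increasing path whose endpoints are at distance $\Omega((\log n/\log\log n)^{3/2})$.

-- Computing a maximal independent set needs the same number of rounds in graphs that are partitioned into $n$ large cliques. Thus the number of nodes in Luby's logarithmic bound cannot be replaced by the independence number.

The proof bounds the Jacobian of a map built from smallest enclosing balls. The bound is tight up to a constant factor for our graphs, and the exponent $3/2$ is optimal among graphs of constant Euclidean distortion. For general graphs, the right exponent now lies between $3/2$ and $2$.
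\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

This paper proves a lower bound for the task that network decompositions were designed for: running a sequential greedy algorithm in a distributed network. In general, this task takes polynomially more than $\log n$ rounds, no matter which structure is used to coordinate the nodes.

A greedy algorithm visits the nodes in an arbitrary order. Each node chooses its output after inspecting its neighborhood, including the outputs already chosen there. The \slocal{} model of Ghaffari, Kuhn and Maus \cite{GKM17} formalizes such algorithms, and the radius of the inspected neighborhood is called the \emph{locality}.

To run a greedy algorithm distributedly, one partitions the network into clusters of diameter $D$ and colors the clusters with $C$ colors, so that adjacent clusters get different colors. The colors are processed one after another, which takes $O(CD)$ rounds. Every graph has such a \emph{network decomposition} with $C,D=O(\log n)$ \cite{LS93}. Hence locality $t$ in \slocal{} translates to $O(t\log^2 n)$ rounds in \local.

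The time needed to \emph{compute} a decomposition deterministically has fallen a great deal. The factor $\log^2 n$ paid for \emph{using} it has stayed the same since the work of Linial and Saks. On the other hand, the best-known greedy problems, such as maximal independent set and $(\Delta+1)$-coloring, can be solved in $O(\log n)$ randomized rounds \cite{Luby86}. It is natural to ask whether some better form of coordination achieves this for all greedy problems. We show that the answer is no.

\subsection{Main Results}

Throughout the paper, $n$ is sufficiently large and
\[
\Lambda(n)=\left(\frac{\log n}{\log\log n}\right)^{3/2}.
\]
Our hard problem is a graph version of the snapshot task from shared-memory computing \cite{AADGMS93}.

\begin{definition}[Snapshot Problem]
Each node $v$ of an $n$-node graph gets an input $x_v\in[n^4]$. It must output a set $S_v\subseteq[n^4]$ with $x_v\in S_v$ and $|S_v|\le n$. For every edge $\{u,v\}$, we require $S_u\subseteq S_v$ or $S_v\subseteq S_u$.
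\end{definition}

A solution can be verified in one round. The problem also has a greedy algorithm of locality one: a node outputs its own input together with everything that its previously visited neighbors have output.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a constant $c>0$ and, for every large $n$, a connected $n$-node graph with the following property. On uniformly random inputs, every \local{} algorithm with at most $c\Lambda(n)$ rounds solves the snapshot problem with probability at most $1/n$.

This holds even if the nodes know the graph, share randomness or entanglement, and communicate quantumly.
\end{theorem}

The loss is multiplicative. For every $t\le\sqrt n$, there is a problem of locality $t$ that needs $\Omega(t\Lambda(n))$ rounds. For $t\ge\log n$, this already happens in graphs of maximum degree three (Corollary~\ref{cor:allt}).

\paragraph{Low-Diameter Orderings}
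Fix a linear order of the nodes of a graph. A path is \emph{increasing} if it visits its nodes in this order. The \emph{diameter} of the ordering is the largest distance in the graph between the endpoints of an increasing path. This notion, from \cite{GKM17}, measures how far information can travel when a greedy algorithm follows the ordering. Network decompositions give orderings of diameter $O(\log^2 n)$.

\begin{theorem}[Lower Bound for Orderings]\label{thm:ordering}
For every large $n$, there is a connected $n$-node graph in which every ordering has diameter $\Omega(\Lambda(n))$.
\end{theorem}

\paragraph{Maximal Independent Set}
The outputs of the snapshot problem record the history of the computation, and one might suspect that this is the only source of hardness. It is not: the same obstacle appears in the maximal independent set problem (MIS).

\begin{theorem}[MIS in a Union of Cliques]\label{thm:mis}
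There is a constant $c>0$ such that the following holds for every large $n$ and some $N=2^{\Theta(n^3\log n)}$. There is a distribution over $N$-node graphs, each partitioned into $n$ cliques, on which every randomized \local{} algorithm with at most $c\Lambda(n)$ rounds finds an MIS with probability at most $1/n$. This holds even if the nodes know the partition and share randomness.
\end{theorem}

If the partition is known, $O(\log^2 n)$ rounds suffice, since we can contract the cliques and use a network decomposition. Note that $n\le\log N$ in the theorem. Graphs covered by logarithmically many small balls are the instances left over by shattering algorithms for MIS \cite{BEPS16,Gha16}. Theorem~\ref{thm:mis} shows that worst-case instances of this kind need $(\log\log N)^{3/2-o(1)}$ rounds.

\paragraph{Tightness}
Our hard graphs are unit ball graphs in Euclidean space of dimension $k=\Theta(\log n/\log\log n)$. We show that their best ordering has diameter $\Theta(k^{3/2})$. More generally, we prove the following upper bound.

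\begin{theorem}[Orderings for Euclidean Graphs]\label{thm:upper}
If the metric of a connected $n$-node graph embeds in Euclidean space with distortion $\alpha$, then the graph has an ordering of diameter $O(\alpha\log^{3/2}n)$.
\end{theorem}

We do not determine the right bound for general graphs. A gap of about $\sqrt{\log n}$ remains between Theorem~\ref{thm:main} and the bound from network decompositions. Theorem~\ref{thm:upper} shows that a larger exponent in Theorem~\ref{thm:ordering} would require graphs that are far from Euclidean.

\subsection{Previous Work and Barriers}

\paragraph{Building Network Decompositions}
Network decompositions were introduced in \cite{AGLP89}. Linial and Saks \cite{LS93} computed them with $C,D=O(\log n)$ in $O(\log^2 n)$ randomized rounds. Rozho\v{n} and Ghaffari \cite{RG20} gave the first deterministic algorithm with polylogarithmic complexity. Rozho\v{n} \textcircled{r} Elkin \textcircled{r} Grunau \textcircled{r} Haeupler \cite{REGH22} obtained faster strong-diameter decompositions and extended this line of work to weighted graphs.

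Ghaffari and Grunau \cite{GG24} then computed decompositions with $C,D=O(\log n)$ deterministically in $\widetilde O(\log^2 n)$ rounds.\footnote{Here $\widetilde O$ and $\widetilde\Omega$ hide factors polynomial in $\log\log n$.} So in the \local{} model, building a decomposition is now essentially as cheap as using it. The cost of using it is also paid by the general derandomization theorem of \cite{GHK18}, which passes through \slocal.

\paragraph{Lower Bounds for Network Decompositions}
The lower bounds of \cite{LS93} imply that $CD=\widetilde\Omega(\log^2 n)$ in the worst case. This limits one particular way of running greedy algorithms, and it does not transfer to other ways.

The two factors have different sources. Many colors are forced by a topological argument in high-dimensional grids. A large diameter is forced by graphs of high girth and high chromatic number, such as suitable expanders. Neither example is hard for greedy algorithms. An expander has diameter $O(\log n)$, and a grid with all diagonals has an ordering of diameter $O(\log n)$ by Theorem~\ref{thm:cubes}. The latter ordering uses many layers of large clusters, but their diameters do not add up along an increasing path. A lower bound has to account for such savings.

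\paragraph{Lower Bounds for Greedy Problems}
Lower bounds are known for several specific problems of locality one. A first-fit coloring needs $\Omega(\log n/\log\log n)$ rounds \cite{GKKKN09}. For MIS, there is a randomized bound of $\Omega(\sqrt{\log n/\log\log n})$ \cite{KMW16} and a deterministic bound of $\Omega(\log n/\log\log n)$ \cite{BBHORS21}. Recently, Khoury and Schild \cite{KS26} ruled out truly sublogarithmic algorithms for MIS.

None of these bounds exceeds $\log n$. Arguments that need neighborhoods to look like regular trees cannot pass this threshold, since such neighborhoods run out of nodes at radius $O(\log n)$.

\subsection{Our Techniques and Contributions}

\paragraph{Nested Families}
All our lower bounds reduce to one combinatorial statement. From a fast algorithm, we extract for every node $v$ a set $R_v$ of nearby nodes, which one should think of as the nodes that $v$ depends on. The set contains $v$, and the sets of adjacent nodes are comparable by inclusion. We prove that in a $k$-dimensional unit ball graph, one of these sets must reach to distance $\Omega(k^{3/2})$.

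\paragraph{Centers of Nested Sets}
We replace each set by the center of its smallest enclosing ball. When a set grows, the squared distance moved by this center is at most the increase of the squared radius. This inequality is known from the study of core-sets \cite{BC03}. Choosing slowly moving points in nested sets is also the theme of nested convex body chasing \cite{BKLLS20}.

\paragraph{Blurry Binary Search}
Next, we interpolate between the centers of nearby nodes. There are exponentially many such nodes, and a direct average gives too weak a bound on the derivative. We select the squared radius bit by bit and blur each binary decision over a short distance. This is inspired by the binary search version \cite{REGH22} of blurry ball growing \cite{BEL20}. For us, the important feature is that the early bits contribute matrices of small rank to the derivative, while the late bits contribute matrices of small norm.

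\paragraph{Main Contribution: A Volume Argument}
If all sets have radius $O(T)$, the interpolated map moves every point by $O(T)$, and its Jacobian determinant is at most $(O(T)/k^{3/2})^k$. A continuous map that moves points only a little cannot shrink the volume of a large cube by much. This forces $T=\Omega(k^{3/2})$.

The strategy of comparing the degree of an averaged map with its Jacobian comes from Riemannian geometry, in particular from the barycenter method \cite{BCG95}. The new ingredient is the bound on the singular values that follows from nestedness.

\subsection{Roadmap}

Section~\ref{sec:prelim} defines the models and the hard graphs. Section~\ref{sec:upper} proves the upper bounds. The lower bounds do not depend on it, but it explains the exponent $3/2$. Section~\ref{sec:blurry} develops the blurry binary search. Section~\ref{sec:lower} proves the lower bound for nested families and derives Theorems~\ref{thm:main} and~\ref{thm:ordering}. Theorem~\ref{thm:mis} is proven in Appendix~\ref{sec:mis}.

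\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic Notation}
Graphs are finite, simple and unweighted, and $d_G$ is the distance in $G$. We write $[m]=\{1,\dots,m\}$. Logarithms are in base two. The Euclidean norm of a vector $x$ is $|x|$. The singular values of a $k\times k$ matrix $A$ are $s_1(A)\ge\dots\ge s_k(A)$. Their product is $|\det A|$, and their sum is the nuclear norm $\|A\|_*$. For vectors $x,y$ we have $\|xy^\top\|_*=|x|\,|y|$.

\paragraph{Standard Facts}
We use the following three results.
\begin{enumerate}
\item Every continuous map from a closed cube to itself has a fixed point (Brouwer's theorem).
\item A Lipschitz map between Euclidean spaces is differentiable almost everywhere. If $Q\subseteq\R^k$ is a cube and $F\colon Q\to\R^k$ is Lipschitz, then the area formula \cite{EG92} gives
\begin{equation}\label{eq:area}
\vol(F(Q))\le\int_Q|\det DF(x)|\,dx.
\end{equation}
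\item If $\rank A\le r$, $j\ge1$ and $r+j\le k$, then Weyl's inequality \cite{HJ91} gives
\begin{equation}\label{eq:weyl}
s_{r+j}(A+B)\le s_j(B)\le\|B\|_*/j.
\end{equation}
\end{enumerate}

\paragraph{Nested Families}
The following definition is central to the paper.

\begin{definition}[Nested Family]
A \emph{nested family} of a graph $G$ assigns a set $R_v\subseteq V(G)$ to each node $v$ such that
\begin{enumerate}
\item $v\in R_v$ for every node $v$, and
\item $R_u\subseteq R_v$ or $R_v\subseteq R_u$ for every edge $\{u,v\}$.
\end{enumerate}
Its \emph{radius} is $\max\{d_G(u,v): v\in V(G),\,u\in R_v\}$.
\end{definition}

\paragraph{The Hard Graphs}
Let $k\ge2$ be a power of two, and let $Q_k=[-k^{3/2},k^{3/2}]^k$. The nodes of the graph $G_k$ are the points of the lattice $k^{-1/2}\Z^k$ that lie in $Q_k$. Two distinct nodes $u,v$ are adjacent if $|u-v|\le2$. The graph has $(2k^2+1)^k\le k^{4k}$ nodes.

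By rounding each coordinate, we see that every point of $Q_k$ is within distance $1/2$ of a node. Moreover,
\begin{equation}\label{eq:metric}
|u-v|/2\le d_{G_k}(u,v)\le\lceil|u-v|\rceil.
\end{equation}
For the upper bound, cut the segment from $u$ to $v$ into $\lceil|u-v|\rceil$ equal pieces and round each division point to a nearest node.

Given $n$, let $k(n)$ be the largest power of two $k$ with $k^{4k}\le n^{1/5}$. Then $k(n)^{3/2}=\Theta(\Lambda(n))$. The graph $G^{(n)}$ is obtained from $G_{k(n)}$ by attaching a path to one node, so that the total number of nodes is $n$. This does not change the distances between the original nodes.

\subsection{Computational Models}

\paragraph{\local{} Model \cite{Lin92}}
The nodes of the graph have unique identifiers and communicate with their neighbors in synchronous rounds. Message sizes and local computation are unrestricted. We allow the algorithm to depend on the graph.

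For the snapshot problem we use only one property of a $T$-round algorithm: the distribution of the output of $v$ does not depend on the inputs of nodes at distance more than $T$ from $v$. This property also holds with shared randomness, shared entanglement and quantum messages \cite{GKM09}.

\paragraph{\slocal{} Model \cite{GKM17}}
The nodes are processed one at a time, in an order chosen by an adversary. In an algorithm of locality $t$, the current node reads the inputs and the stored states of all nodes within distance $t$. It then fixes its output and its own state.

If $t=1$ and the order has diameter $D$, then every output is determined by the ball of radius $D+1$ around the node. Given such an ordering, the algorithm can therefore be run in $O(D+1)$ rounds of \local.

\section{Orderings of Diameter $O(k^{3/2})$ in Dimension $k$}\label{sec:upper}

In this section we construct good orderings for graphs with a low-dimensional representation.

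\begin{theorem}\label{thm:cubes}
Let $G$ be a graph and let $f\colon V(G)\to\R^k$ satisfy $\|f(u)-f(v)\|_\infty\le1$ for every edge $\{u,v\}$. Then $G$ has an ordering such that the endpoints $u,v$ of every increasing path satisfy $\|f(u)-f(v)\|_\infty<8k$.
\end{theorem}

\subsection{Intuition and Proof Sketch}

Tile $\R^k$ by cubes of side $4k$. We first process the nodes deep inside the cubes, then the nodes near the facets, then those near faces of codimension two, and so on. This is the classical cover by thickened faces from dimension theory. If the thickness grows with the codimension, then adjacent nodes belong to nested faces. An increasing path can therefore only pass from a face to a subface, and it stays close to one cube.

The side must be of order $k$ to leave room for $k$ different thicknesses. A cube of this side has Euclidean diameter of order $k^{3/2}$.

\subsection{Proof of Theorem~\ref{thm:cubes}}

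\begin{proof}
Let $\delta_i(v)$ be the distance from $f_i(v)$ to the nearest multiple of $4k$. For each node $v$, choose a set $A_v\subseteq[k]$ that maximizes
\[
g_v(A)=|A|^2-\sum_{i\in A}\delta_i(v).
\]
Order the nodes by increasing $|A_v|$, breaking ties arbitrarily.

We first show that adjacent nodes $u,v$ have comparable sets. Let $a=|A_u\setminus A_v|$ and $b=|A_v\setminus A_u|$. By the choice of $A_u$ and $A_v$,
\begin{align*}
0&\ge g_u(A_u\cup A_v)-g_u(A_u)+g_v(A_u\cap A_v)-g_v(A_v)\\
&=2ab-\sum_{i\in A_v\setminus A_u}\big(\delta_i(u)-\delta_i(v)\big)\ \ge\ 2ab-b.
\end{align*}
Hence $a=0$ or $b=0$. It follows that the sets $A_v$ can only grow along an increasing path.

Now fix a coordinate $i$. If $i\notin A_v$, then adding $i$ does not increase $g_v$, so $\delta_i(v)\ge1$. If $i\in A_v$, then removing $i$ does not increase $g_v$, so $\delta_i(v)\le2k-1$. Each of these two conditions confines $f_i(v)$ to a union of intervals of length $4k-2$ that are separated by gaps of length two. An edge cannot cross such a gap.

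An increasing path consists of a first part with $i\notin A_v$ and a second part with $i\in A_v$, either of which may be empty. Each part stays in one interval. So $f_i$ changes by at most $2(4k-2)+1<8k$ along the path.
\end{proof}

\subsection{Corollaries}

\begin{corollary}\label{cor:gk-upper}
The graph $G_k$ has an ordering of diameter $O(k^{3/2})$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:cubes} with $f(v)=v/2$. The endpoints of an increasing path satisfy $|u-v|<16k^{3/2}$, and \eqref{eq:metric} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By the Johnson--Lindenstrauss lemma \cite{JL84}, any $n$ points of a Euclidean space embed with distortion two in dimension $k=O(\log n)$. So there is a map $f\colon V(G)\to\R^k$ with $d_G(u,v)/(2\alpha)\le|f(u)-f(v)|\le d_G(u,v)$. The ordering from Theorem~\ref{thm:cubes} has diameter at most $2\alpha\cdot\sqrt k\cdot8k$.
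\end{proof}

\section{Blurry Binary Search}\label{sec:blurry}

In this section we solve an interpolation problem. Every node of $G_k$ holds a real \emph{key} and a \emph{center} in $\R^k$, and adjacent nodes with similar keys have similar centers. We want a Lipschitz map that sends each point to an average of the centers of nearby nodes and has a small Jacobian determinant.

\subsection{Intuition and Proof Sketch}

A point $x$ can find the key of its nearest node by binary search. It splits the current interval of keys into two halves and continues in the half that contains the key of the closer node. To make this continuous, we let the point choose randomly whenever the two distances differ by less than a \emph{width} $\theta_\ell$, where $\ell$ is the depth of the search. If the widths have a small sum, the search still ends at the key of a nearby node. We map $x$ to the expected center of that node.

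At depth $\ell$ there are $2^\ell$ intervals, and the decision in each of them contributes a matrix of rank one to the derivative. The two outcomes of this decision have keys within $2^{-\ell}$ of each other, so their centers are close. Thus each depth comes with both a rank bound and a norm bound.

The determinant is most sensitive to the depths near $\log k$. We give these depths the largest widths.

\subsection{General Result}

\begin{theorem}[Blurry Binary Search]\label{thm:blurry}
Suppose that we are given the following.
\begin{enumerate}
\item A key $\rho_v\in[0,1)$ and a center $c_v\in\R^k$ for every node $v$ of $G_k$.
\item A number $T>0$ such that, for every edge $\{u,v\}$,
\begin{equation}\label{eq:holder}
|c_u-c_v|\le T\,|\rho_u-\rho_v|^{1/2}.
\end{equation}
\item Positive widths $\theta_0,\theta_1,\dots$ with $\sum_\ell\theta_\ell<1/2$.
\end{enumerate}
Then there is a Lipschitz map $F\colon Q_k\to\R^k$ with the following properties.
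\begin{enumerate}
\item For every $x$, the point $F(x)$ lies in the convex hull of $\{c_v:|v-x|<1\}$.
\item For almost every $x$, the derivative $DF(x)$ is a finite sum $\sum_{\ell\ge0}A_\ell$ of matrices with
\[
\rank A_\ell\le2^\ell\qquad\text{and}\qquad\|A_\ell\|_*\le T\,2^{-\ell/2}/\theta_\ell.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
An \emph{interval of depth $\ell$} is a set $[j2^{-\ell},(j+1)2^{-\ell})$ with $0\le j<2^\ell$. Choose $h\ge1$ so large that different keys lie in different intervals of depth $h$. We call the intervals of depth $h$ \emph{leaves}. The two halves of an interval $I$ are denoted by $I_0$ and $I_1$.

\paragraph{The Search}
For an interval $I$ and a point $x\in\R^k$, let
\[
d_I(x)=\min\big(\{2\}\cup\{|x-v|:\rho_v\in I\}\big).
\]
This function is $1$-Lipschitz, and $d_I=\min(d_{I_0},d_{I_1})$. If $I$ has depth $\ell<h$, let
\[
q_I(x)=\max\left(0,\ \min\left(1,\ \frac12+\frac{d_{I_1}(x)-d_{I_0}(x)}{2\theta_\ell}\right)\right).
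\]
This function is $(1/\theta_\ell)$-Lipschitz. The search moves from $I$ to $I_0$ with probability $q_I(x)$, and to $I_1$ otherwise. The probabilities of visiting the intervals are therefore
\[
p_{[0,1)}=1,\qquad p_{I_0}=p_I\,q_I,\qquad p_{I_1}=p_I\,(1-q_I).
\]
At each depth they sum to one. Let $\gamma=1/2+\sum_\ell\theta_\ell<1$.

\begin{claim}\label{cl:near}
If $x\in Q_k$ and $J$ is a leaf with $p_J(x)>0$, then some node $v$ has $\rho_v\in J$ and $|v-x|\le\gamma$.
\end{claim}
\begin{proof}
We have $d_{[0,1)}(x)\le1/2$. If $I$ has depth $\ell$ and $q_I(x)>0$, then $d_{I_0}(x)<d_{I_1}(x)+\theta_\ell$, and so $d_{I_0}(x)\le d_I(x)+\theta_\ell$. In the same way, $q_I(x)<1$ implies $d_{I_1}(x)\le d_I(x)+\theta_\ell$. Summing over the ancestors of $J$ gives $d_J(x)\le\gamma<2$.
\end{proof}

\paragraph{The Map}
For a leaf $J$ with $p_J(x)>0$, let $c_J(x)$ be the center of any node $v$ with $\rho_v\in J$ and $|v-x|<1$. Two distinct such nodes are adjacent and have the same key, so they have the same center by \eqref{eq:holder}. We define
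\[
F(x)=\sum_{J:\,p_J(x)>0}p_J(x)\,c_J(x).
\]
The first property of the theorem is immediate. For the second one, we show that near any point the vectors $c_J(x)$ can be replaced by constants.

\begin{claim}\label{cl:local}
For every $x_0\in Q_k$ there are vectors $z_J$, one for each leaf $J$, such that
\begin{enumerate}
\item $F(x)=\sum_Jp_J(x)z_J$ for all $x\in Q_k$ with $|x-x_0|<1-\gamma$, and
\item $|z_J-z_{J'}|\le T2^{-\ell/2}$ whenever $J$ and $J'$ lie in a common interval of depth $\ell$.
\end{enumerate}
\end{claim}
\begin{proof}
The nodes $v$ with $|v-x_0|<1$ form a nonempty clique $U$. Call an interval $I$ \emph{occupied} if it contains the key of a node of $U$, and fix one such node $v(I)$. For a leaf $J$, let $I$ be the deepest occupied interval containing $J$, and set $z_J=c_{v(I)}$.

Suppose that $x\in Q_k$, $|x-x_0|<1-\gamma$ and $p_J(x)>0$. The node $v$ from Claim~\ref{cl:near} lies in $U$. So $J$ is occupied, and $v$ and $v(J)$ have the same key and hence the same center. This gives $c_J(x)=z_J$ and proves the first part.

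Now let $J,J'$ lie in an interval $I$ of depth $\ell$. If $I$ is occupied, then $z_J$ and $z_{J'}$ are centers of nodes of $U$ with keys in $I$, and \eqref{eq:holder} applies. Otherwise, $J$ and $J'$ have the same deepest occupied ancestor, and $z_J=z_{J'}$.
\end{proof}

The functions $p_J$ are Lipschitz. By Claim~\ref{cl:local}, the map $F$ is locally Lipschitz on the compact convex set $Q_k$, and hence Lipschitz.

\paragraph{The Derivative}
Almost every $x_0\in Q_k$ is an interior point at which all the functions $q_I$ are differentiable. Fix such a point, together with the vectors $z_J$ from Claim~\ref{cl:local}. Define $F_J=z_J$ for the leaves, and
\[
F_I=q_IF_{I_0}+(1-q_I)F_{I_1}
\]
for the other intervals. Then $F=F_{[0,1)}$ near $x_0$. At $x_0$, the product rule gives
\[
DF_I=q_I\,DF_{I_0}+(1-q_I)\,DF_{I_1}+(F_{I_0}-F_{I_1})(\nabla q_I)^\top.
\]
Since $DF_J=0$ for the leaves, we obtain $DF(x_0)=\sum_{\ell<h}A_\ell$ with
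\[
A_\ell=\sum_{I\text{ of depth }\ell}p_I\,(F_{I_0}-F_{I_1})(\nabla q_I)^\top,
\]
where all functions are evaluated at $x_0$.

The matrix $A_\ell$ is a sum of $2^\ell$ matrices of rank at most one. Both $F_{I_0}$ and $F_{I_1}$ are convex combinations of the vectors $z_J$ with $J\subseteq I$, so $|F_{I_0}-F_{I_1}|\le T2^{-\ell/2}$. Together with $|\nabla q_I|\le1/\theta_\ell$ and $\sum_Ip_I=1$, this gives $\|A_\ell\|_*\le T2^{-\ell/2}/\theta_\ell$.
\end{proof}

\subsection{Corollaries}

We now choose the widths and bound the determinant.

\begin{corollary}\label{cor:det}
Suppose that keys in $[0,1)$ and centers satisfy \eqref{eq:holder}. Then there is a Lipschitz map $F\colon Q_k\to\R^k$ with the first property of Theorem~\ref{thm:blurry} such that, almost everywhere,
\[
|\det DF(x)|\le\left(\frac{12000\,T}{k^{3/2}}\right)^k.
\]
\end{corollary}

\begin{proof}
Write $k=2^\kappa$, and apply Theorem~\ref{thm:blurry} with
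\[
\theta_\ell=\tfrac1{24}\,2^{-|\ell-\kappa|/4}.
\]
This is allowed because $\sum_{j\in\Z}2^{-|j|/4}<12$. Fix a point $x$ at which the second property of the theorem holds.

Let $0\le\ell\le\kappa$. The sum $\sum_{i<\ell}A_i$ has rank at most $2^\ell-1$. For $i\ge\ell$ we have $|i-\kappa|\le(\kappa-\ell)+(i-\ell)$, and therefore
\[
\Big\|\sum_{i\ge\ell}A_i\Big\|_*
\le24\,T\,2^{-\ell/2}\,2^{(\kappa-\ell)/4}\sum_{j\ge0}2^{-j/4}
\le160\,T\,k^{1/4}\,2^{-3\ell/4}.
\]

Given $m\in[k]$, let $\ell\ge0$ be the largest integer with $2^{\ell+1}-1\le m$. Then $\ell\le\kappa$ and $2^\ell>m/4$. Applying \eqref{eq:weyl} with $r=2^\ell-1$ and $j=2^\ell$, we get
\[
s_m(DF(x))\le160\,T\,k^{1/4}\,2^{-7\ell/4}\le2000\,T\,k^{1/4}\,m^{-7/4}.
\]
We multiply these bounds over all $m$ and use $k!\ge(k/e)^k$:
\[
|\det DF(x)|\le\frac{(2000\,T\,k^{1/4})^k}{(k!)^{7/4}}
\le\left(\frac{2000\,e^{7/4}\,T}{k^{3/2}}\right)^k.
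\]
Finally, $e^{7/4}<6$.
\end{proof}

\section{A General Lower Bound}\label{sec:lower}

In this section we prove the statement behind all our lower bounds.

\begin{theorem}\label{thm:nested}
Every nested family of $G_k$ has radius at least $10^{-5}k^{3/2}$.
\end{theorem}

\subsection{Intuition and Proof Sketch}

The nodes near a point form a clique, so their sets form a chain. Suppose that all sets have radius at most $T$. If we divide the range of the squared radius into $m$ equal parts, then within one part the center of the smallest enclosing ball moves by at most $T/\sqrt m$.

Hence, after we remove $m$ directions, the derivative of the averaged center has nuclear norm about $T/\sqrt m$. This budget is shared by the next $m$ singular values, so the $2m$-th singular value is at most about $T/m^{3/2}$. Corollary~\ref{cor:det} turns this into a bound on the determinant.

On the other hand, the averaged center of a point is close to the point itself. So the image of the cube contains most of its width in every direction, and the geometric mean of the singular values cannot be small everywhere.

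\subsection{Main Proof}

We start with the known inequality for enclosing balls and include its short proof.

\begin{lemma}\label{lem:balls}
Let $S\subseteq S'$ be finite nonempty subsets of $\R^k$. Suppose that their smallest enclosing balls have centers $c,c'$ and radii $r,r'$. Then $|c-c'|^2\le r'^2-r^2$.
\end{lemma}

\begin{proof}
The function $\phi(y)=\max_{s\in S}|y-s|^2$ attains its minimum $r^2$ at $c$. The function $\phi(y)-|y|^2$ is a maximum of affine functions, so it is convex. For $0<\lambda<1$, this gives
\[
r^2\le\phi\big((1-\lambda)c+\lambda c'\big)\le(1-\lambda)r^2+\lambda\phi(c')-\lambda(1-\lambda)|c-c'|^2.
\]
Subtract $(1-\lambda)r^2$, divide by $\lambda$, and let $\lambda$ tend to zero. We get $r^2+|c-c'|^2\le\phi(c')$. Since $S\subseteq S'$, we have $\phi(c')\le r'^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nested}]
Let $(R_v)$ be a nested family of radius $D$. Since $G_k$ has an edge, $D\ge1$. Set $T=2D+1\le3D$. If $T>k^{3/2}/2$, we are done, so assume that $T\le k^{3/2}/2$.

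\paragraph{Keys and Centers}
Let $c_v$ and $r_v$ be the center and the radius of the smallest Euclidean ball containing $R_v$. By \eqref{eq:metric}, the set $R_v$ lies within Euclidean distance $2D$ of $v$. Since $v\in R_v$, we get
\begin{equation}\label{eq:close}
|c_v-v|\le r_v\le2D=T-1.
\end{equation}
Define the key $\rho_v=r_v^2/T^2\in[0,1)$. The sets of adjacent nodes are comparable, so Lemma~\ref{lem:balls} shows that \eqref{eq:holder} holds. Let $F$ be the map from Corollary~\ref{cor:det}.

\paragraph{The Image Is Large}
The point $F(x)$ is a convex combination of centers $c_v$ with $|v-x|<1$. By \eqref{eq:close}, we have $|F(x)-x|\le T\le k^{3/2}/2$ for every $x\in Q_k$.

Let $y$ be any point of the cube $\frac12Q_k$. The continuous map $x\mapsto y+x-F(x)$ sends $Q_k$ into itself. By Brouwer's theorem it has a fixed point $x$, and this point satisfies $F(x)=y$. Hence $F(Q_k)$ contains $\frac12Q_k$.

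\paragraph{Comparing Volumes}
By \eqref{eq:area} and Corollary~\ref{cor:det},
\[
2^{-k}\vol(Q_k)\le\vol(F(Q_k))\le\left(\frac{12000\,T}{k^{3/2}}\right)^k\vol(Q_k).
\]
It follows that $T\ge k^{3/2}/24000$, and so $D\ge T/3\ge10^{-5}k^{3/2}$.
\end{proof}

\subsection{Corollaries}

\begin{corollary}\label{cor:padded}
Every nested family of $G^{(n)}$ has radius $\Omega(\Lambda(n))$.
\end{corollary}
\begin{proof}
Keep only the sets of the nodes of $G_{k(n)}$, and intersect them with $V(G_{k(n)})$. The result is a nested family of $G_{k(n)}$ whose radius is no larger. Now apply Theorem~\ref{thm:nested}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordering}]
Given an ordering of $G^{(n)}$, let $R_v$ be the set of nodes from which an increasing path leads to $v$. This includes $v$ itself. If $u$ is an earlier neighbor of $v$, then $R_u\subseteq R_v$. So the sets form a nested family. Its radius equals the diameter of the ordering, and Corollary~\ref{cor:padded} applies.
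\end{proof}

The same argument applies to $G_k$. Together with Corollary~\ref{cor:gk-upper}, it shows that the best ordering of $G_k$ has diameter $\Theta(k^{3/2})$.

Next we prove the distributed lower bound for every locality. In the \emph{distance-$t$ snapshot problem}, the output sets must be comparable for all pairs of nodes at distance at most $t$. This problem has an \slocal{} algorithm of locality $t$, in which a node outputs its input together with all earlier outputs within distance $t$. These sets contain only actual inputs, so they have size at most $n$. Theorem~\ref{thm:main} is the case $t=1$ of the next statement.

\begin{corollary}\label{cor:allt}
There is a constant $c>0$ such that for every large $n$ and every integer $1\le t\le\sqrt n$, some connected $n$-node graph $G$ has the following property. On uniformly random inputs, every algorithm with at most $c\,t\Lambda(n)$ rounds solves the distance-$t$ snapshot problem on $G$ with probability at most $1/n$. This holds for all algorithms allowed in Theorem~\ref{thm:main}. If $t\ge\log n$, then $G$ can be chosen with maximum degree three.
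\end{corollary}

\begin{proof}
Let $k=k(n)$ and $n_0=|V(G_k)|\le n^{1/5}$. We construct a graph $G$ that contains the nodes of $G_k$ and satisfies, for all $u,v\in V(G_k)$,
\begin{equation}\label{eq:stretch}
\frac t2\,d_{G_k}(u,v)\le d_G(u,v)\le t\,d_{G_k}(u,v).
\end{equation}

If $t<\log n$, replace every edge of $G_k$ by a path of length $t$. If $t\ge\log n$, make every node of $G_k$ the root of a complete binary tree of depth $b=\lceil\log n_0\rceil\le t/4$. Replace every edge of $G_k$ by a path of length $t-2b$ between leaves of the two corresponding trees, using each leaf at most once.

In both cases \eqref{eq:stretch} holds, and the number of nodes is $O(n_0^2t)=O(n^{9/10})$. We reach exactly $n$ nodes by attaching a path to one node of $G_k$. In the second case, the maximum degree is three.

Now consider an algorithm with $T<10^{-5}k^{3/2}t/2$ rounds. Call an ordered pair $(u,v)$ of nodes \emph{lucky} if $d_G(u,v)>T$, $|S_v|\le n$ and $x_u\in S_v$. If $d_G(u,v)>T$, then $S_v$ is independent of $x_u$, so the pair is lucky with probability at most $n/n^4$. By a union bound, a lucky pair exists with probability at most $1/n$.

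Suppose that the output is correct and that there is no lucky pair. For $v\in V(G_k)$, define
\[
R_v=\{u\in V(G_k):x_u\in S_v\}.
\]
By correctness and the upper bound in \eqref{eq:stretch}, this is a nested family of $G_k$. Every $u\in R_v$ satisfies $d_G(u,v)\le T$. By the lower bound in \eqref{eq:stretch}, the family has radius at most $2T/t<10^{-5}k^{3/2}$. This contradicts Theorem~\ref{thm:nested}. Hence the output can be correct only if a lucky pair exists.
\end{proof}

\appendix

\section{Maximal Independent Set}\label{sec:mis}

In this section we prove Theorem~\ref{thm:mis}. The MIS instances encode a list labeling problem on $G=G^{(n)}$. Each node picks a vertex of a fixed graph $H$ from its own list, and adjacent nodes must pick adjacent vertices of $H$.

We choose $H$ so that every partial solution can be extended, as in $(\Delta+1)$-coloring. At the same time, all small subgraphs of $H$ are sparse. Suppose that two adjacent nodes each depended strongly on an input that the other one ignores. Varying these two inputs would then produce a small dense subgraph of $H$. So the dependencies of a correct algorithm must form a nested family.

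We use the parameters
\[
K=n^9,\qquad M=K^{n^2+1},\qquad L=M^{5n}.
\]

\subsection{The Target Graph}

\begin{lemma}\label{lem:target}
There is a graph $H$ whose vertex set $\Sigma$ is partitioned into lists $\Sigma_1,\dots,\Sigma_M$ of size $L$, with the following properties.
\begin{enumerate}
\item Extension Property: Every set of at most $n$ vertices has a common neighbor in every list.
\item Sparsity Property: Every subgraph with at most $2M^2$ vertices has an orientation with out-degrees at most $6n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Include every edge independently with probability $p=M^{-4}$. Note that $|\Sigma|=M^{5n+1}$.

A fixed set of $n$ vertices has no common neighbor in a fixed list with probability at most $(1-p^n)^{L-n}\le\exp(-M^n/2)$. There are at most $M|\Sigma|^n\le M^{7n^2}$ choices of the set and the list. So the extension property fails with probability $o(1)$.

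For $1\le m\le2M^2$, the probability that some $m$ vertices span at least $3nm$ edges is at most
\[
|\Sigma|^m\left(\frac{e\binom m2p}{3nm}\right)^{3nm}\le\left(M^{5n+1}\cdot M^{-6n}\right)^m=M^{-(n-1)m}.
\]
These bounds sum to $o(1)$. If no such set exists, then every nonempty subgraph with at most $2M^2$ vertices has a vertex of degree at most $6n$. Repeatedly removing such a vertex, and orienting its remaining edges away from it, gives the sparsity property.
\end{proof}

The next lemma makes the argument about two inputs precise. Let $f,g\colon[M]^2\to\Sigma$ be two tables, and let $a\ge1$. We call a cell \emph{$a$-crossed} if
\begin{enumerate}
\item its $f$-value and its $g$-value are adjacent in $H$,
\item in the table $f$, its value occurs at least $aK$ times in its row and at most $a$ times in its column, and
\item in the table $g$, its value occurs at least $aK$ times in its column and at most $a$ times in its row.
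\end{enumerate}

\begin{lemma}\label{lem:crossed}
The fraction of $a$-crossed cells is at most $96n/K$.
\end{lemma}

\begin{proof}
Let $B$ be the set of crossed cells, and suppose that $|B|=\eps M^2>0$. Set $b=\eps aK/4$.

Discard a crossed cell if fewer than $b$ cells of $B$ in its row have the same $f$-value. In each row, $f$ takes at most $M/(aK)$ values on crossed cells. So we discard at most $M\cdot\frac{M}{aK}\cdot b=|B|/4$ cells. Also discard a crossed cell if fewer than $b$ cells of $B$ in its column have the same $g$-value. By the same count, at least $|B|/2$ cells remain.

Let $n_f(\sigma)$ be the number of cells of $B$ with $f$-value $\sigma$, and define $n_g(\tau)$ analogously. The remaining cells with $f$-value $\sigma$ lie in at most $n_f(\sigma)/b$ rows. In each row, at most $a$ crossed cells have $g$-value $\tau$. Hence at most $a\,n_f(\sigma)/b$ remaining cells have the pair of values $(\sigma,\tau)$. By symmetry, their number is also at most $a\,n_g(\tau)/b$.

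The two tables use at most $2M^2$ vertices of $H$. Orient the edges between these vertices by the sparsity property. For a pair $(\sigma,\tau)$, use the first bound if the edge is oriented away from $\sigma$, and the second bound otherwise. Summing over all pairs gives
\[
\frac{|B|}2\le6n\cdot\frac ab\Big(\sum_\sigma n_f(\sigma)+\sum_\tau n_g(\tau)\Big)=\frac{48n}{\eps K}\,|B|.
\]
Therefore $\eps\le96n/K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mis}}

\begin{proof}
For $x\in[M]^{V(G)}$, we define a graph $\Gamma(x)$ as follows. Its nodes are the pairs $(v,\sigma)$ with $v\in V(G)$ and $\sigma\in\Sigma_{x_v}$, and these pairs also serve as identifiers. The nodes with the same first entry form a clique. In addition, $(u,\sigma)$ and $(v,\tau)$ are adjacent if $\{u,v\}\in E(G)$ and $\{\sigma,\tau\}\notin E(H)$. The graph has $N=nL=2^{\Theta(n^3\log n)}$ nodes. The hard distribution is $\Gamma(x)$ for a uniformly random $x$.

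By the extension property, every MIS of $\Gamma(x)$ contains exactly one node $(v,y_v)$ from each clique. By independence, $\{y_u,y_v\}\in E(H)$ for every edge $\{u,v\}$ of $G$.

Consider a $T$-round algorithm, and fix the random bits of all possible nodes $(v,\sigma)$ and the shared random bits. Define $y_v(x)\in\Sigma_{x_v}$ to be the label of the node that the algorithm selects in the clique of $v$. If it does not select exactly one node there, let $y_v(x)$ be the first label of $\Sigma_{x_v}$. The value $y_v(x)$ depends only on the entries $x_i$ with $d_G(i,v)\le T+1$.

If $T\le c\Lambda(n)$ and $c$ is small enough, then Corollary~\ref{cor:padded} shows that $G$ has no nested family of radius at most $T+1$. We prove that in this case the algorithm is correct on at most a $1/n$ fraction of the vectors $x$. The theorem then follows by averaging over the random bits.

\paragraph{Measuring Dependence}
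Fix $x$. For $v,i\in V(G)$, let $w_{v,i}$ be the number of values $z\in[M]$ such that replacing $x_i$ by $z$ leaves $y_v$ unchanged. The lists are disjoint, so $w_{v,v}=1$. If $d_G(i,v)>T+1$, then $w_{v,i}=M$.

There are $n^2$ numbers $w_{v,i}$. So there is an $s\in\{0,\dots,n^2\}$ such that none of them lies strictly between $K^s$ and $K^{s+1}$. Define
\[
R_v=\{i:w_{v,i}\le K^s\}.
\]
Then $v\in R_v$. Since $K^s<M$, all nodes of $R_v$ are within distance $T+1$ of $v$. Hence these sets do not form a nested family. That is, there are an edge $\{u,v\}$ and nodes $i\in R_u\setminus R_v$ and $j\in R_v\setminus R_u$. We have $i\ne j$, and
\[
w_{u,i},\,w_{v,j}\le K^s\qquad\text{and}\qquad w_{u,j},\,w_{v,i}\ge K^{s+1}.
\]

\paragraph{Counting Correct Inputs}
Keep all entries of $x$ other than $x_i$ and $x_j$ fixed. View $f=y_u$ and $g=y_v$ as tables whose rows are indexed by $x_i$ and whose columns are indexed by $x_j$. If the algorithm is correct on $x$, then the inequalities above show that the cell of $x$ is $K^s$-crossed.

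For a fixed tuple $(u,v,i,j,s)$, we apply Lemma~\ref{lem:crossed} to each setting of the other entries. It shows that at most a $96n/K$ fraction of all vectors $x$ lie in a $K^s$-crossed cell for this tuple. There are at most $2n^6$ tuples. Therefore, the fraction of vectors on which the algorithm is correct is at most $192n^7/K\le1/n$.
\end{proof}

\end{document}
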